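# The Lipschitz-free space over $L_1$ is universal, and the one over $\ell_1$ is weakly sequentially complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lipschitz-free space $\mathcal F(L_1)$ is isomorphic to Pełczyński's universal basis space. It therefore contains every separable Banach space, which answers a question of Dutrieux and Ferenczi in the negative. In contrast, $\mathcal F(X)$ contains no copy of $c_0$ when $X$ is a separable dual. It has property $(V^*)$, and so is weakly sequentially complete, when $X$ is $\ell_1$ or any reflexive space. We also show that $\mathcal F(\mathbb R^n)$ has property $(X)$, solving a problem of Godefroy and Lerner.

## 1. Introduction

All Banach spaces are real. For a pointed metric space $M$, the Lipschitz-free space $\mathcal F(M)$ is the closed span of the evaluations $\delta(x)$ in $\mathrm{Lip}_0(M)^*$. Its dual is $\mathrm{Lip}_0(M)$. A Banach space is *universal* if it contains an isomorphic copy of every separable Banach space.

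A series $\sum u_n$ is *weakly unconditionally Cauchy* (WUC) if its finite signed sums are uniformly bounded. Let $E$ be a Banach space.

- A bounded set $\Gamma\subset E$ is a *$(V^*)$-set* if $\sup_{x\in\Gamma}|\langle x,u_n\rangle|\to0$ for every WUC series $\sum u_n$ in $E^*$. The space $E$ has *property $(V^*)$* if every such set is relatively weakly compact.
- Call $z\in E^{**}$ *$\sigma$-additive* if $z(w^*\text{-}\sum u_n)=\sum z(u_n)$ for every WUC series in $E^*$. The space $E$ has *property $(X)$* if every $\sigma$-additive $z$ belongs to $E$.
- The space $E$ has *property $(u)$* if for every weakly Cauchy sequence $(y_n)$ in $E$ there is a sequence $(s_n)$ such that $\sum(s_{n+1}-s_n)$ is WUC and $y_n-s_n\to0$ weakly. Reflexive spaces and spaces with an unconditional basis have $(u)$.

It is classical (see [HWW]) that
$$(X)\Rightarrow(V^*)\Rightarrow\text{weakly sequentially complete}\Rightarrow\text{no copy of }c_0 .$$

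### Previous results

Every separable Banach space embeds linearly into its free space [GK]. By Aharoni's theorem [A], $\mathcal F(X)$ is therefore universal whenever $X$ contains a bi-Lipschitz copy of $c_0$. Dutrieux and Ferenczi [DF] asked whether the converse holds for Banach spaces $X$. This question led to the following work.

- Cúth, Doucha and Wojtaszczyk [CDW] deduced from a theorem of Bourgain [B] that $\mathcal F(\mathbb R^n)$ is weakly sequentially complete. They asked whether $c_0$ embeds into $\mathcal F(\ell_1)$ [CDW, Question 4].
- Kochanek and Pernecká [KP] proved $(V^*)$ for $\mathcal F(K)$ when $K$ is a compact subset of a superreflexive space.
- Aliaga, Noûs, Petitjean and Procházka [ANPP] deduced that $\mathcal F(X)$ is weakly sequentially complete for superreflexive $X$.
- Aliaga, Pernecká and Quero [APQ] proved $(V^*)$ for the free spaces over Hilbert spaces and Carnot groups. They asked about superreflexive spaces (Question 4), and whether a free space without $c_0$ must be weakly sequentially complete (part of Question 1).

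Godefroy and Lerner [GL] asked whether $\mathcal F(\mathbb R^n)$ has $(X)$; this is also Problem 2 of [KP]. The usual route to such properties, through $L$-embeddedness, is closed: $\mathcal F(X)$ is not $L$-embedded if $\dim X\ge2$ [BGLMPS], and $\mathcal F(\ell_1)$ is not even complemented in its bidual [CK]. To my knowledge, no non-superreflexive $X$ was known for which $\mathcal F(X)$ contains no copy of $c_0$.

### New results

Let $\mathbf P$ be Pełczyński's universal basis space [P]. It has a basis and contains a complemented copy of every separable Banach space with the bounded approximation property (BAP); see [LT, 1.e.13 and 2.d.10].

**Theorem A.** *The space $\mathcal F(L_1)$ is isomorphic to $\mathbf P$. Moreover, there is a compact set $K\subset L_1$ such that $\mathcal F(K)$ contains a complemented copy of $\mathbf P$.*

**Theorem B.** *Let $X=Y^*$ be separable, where $Y$ has property $(u)$. Then $\mathcal F(X)$ has property $(V^*)$. If $M\subset X$ is proper (its closed balls are compact), then $\mathcal F(M)$ has property $(X)$.*

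**Theorem C.** *If $X$ is a separable dual space, then $\mathcal F(X)$ contains no copy of $c_0$.*

These theorems answer the questions above.

**Corollary D.**

1. *$\mathcal F(L_1)$ is universal, although $L_1$ contains no bi-Lipschitz copy of $c_0$.*
2. *$\mathcal F(\ell_1)$ has $(V^*)$. In particular it is not isomorphic to $\mathcal F(L_1)$.*
3. *$\mathcal F(X)$ has $(V^*)$ for every reflexive space $X$.*
4. *$\mathcal F(\mathbb R^n)$ has $(X)$ for every $n$.*
5. *Let $X$ have an unconditional basis. If $X$ contains $c_0$, then $\mathcal F(X)$ is universal. Otherwise $\mathcal F(X)$ has $(V^*)$.*
6. *The free space over the James space contains no copy of $c_0$ but is not weakly sequentially complete.*

Item 2 should be compared with the fact that the duals of $\mathcal F(\ell_1)$ and $\mathcal F(L_1)$ are isomorphic [CCD].

### Methods

For Theorem A we place an infinite-dimensional torus in $L_1$ whose tangent frames are smoothed, rotated copies of the Haar system. A linear quotient map defined on the Haar system then becomes a group homomorphism with *compact* kernel, over which we can average. Averaging over compact groups was used for transportation cost and free spaces in [KN, DK]. The final linearization is that of [GK, GO].

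For Theorems B and C we dominate a functional in $\mathcal F(X)^{**}$ by a measure on $X$ and apply Mazur's lemma to gradients. This replaces the finite combinatorics that required superreflexivity in [KP]. The nested truncations of Section 2 play the role of Bourgain's products of cut-off functions [B, KP].

## 2. A truncation lemma

For a map $g$ defined near a point $x$ of a Banach space, put
$$\operatorname{lip}g(x)=\lim_{r\to0}\operatorname{Lip}(g|_{B(x,r)}).$$
This is upper semicontinuous in $x$ and sublinear in $g$. It equals $\|dg(x)\|$ if $g$ is $C^1$. If $\operatorname{lip}g\le L$ along a segment, then $g$ is $L$-Lipschitz on that segment.

For real functions $g$ and $\tau\ge0$, write $[g]_\tau=\max\{-\tau,\min\{g,\tau\}\}$. Its local and global Lipschitz constants are at most the larger of those of $g$ and $\tau$.

**Lemma 1.** *Let $E,Z$ be Banach spaces and let $W_1\supset W_2\supset\cdots$ be open subsets of $E$. With the convention $\operatorname{dist}(x,\emptyset)=\infty$, put*
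$$\tau_k=2^{-k}\min\{1,\operatorname{dist}(\cdot,E\setminus W_k)\}.\tag{1}$$
*Let $g_k:W_k\to\mathbb R$, $v_k\in B_Z$ and $L\ge1$. Suppose that for every $k$:*

- *$\operatorname{lip}g_k\le L$ on $W_k$;*
- *$|g_k|\le\tau_k$ and $\operatorname{lip}\big(\sum_{j\le k}g_jv_j\big)\le L$ on $W_{k+1}$.*

*Let $\hat g_k=[g_k]_{\tau_k}$ on $W_k$ and $\hat g_k=0$ elsewhere. Then $\sum_k\hat g_kv_k$ converges uniformly to a $(2L+1)$-Lipschitz map on $E$.*

*Proof.* We have $|\hat g_k|\le 2^{-k}$ everywhere, and $\hat g_k=g_k$ on $W_{k+1}$. Fix a segment $[x,y]$. If it lies in every $W_k$, all partial sums are $L$-Lipschitz on it.

Otherwise let $k\ge0$ be the largest index with $[x,y]\subset W_k$, where $W_0=E$. On the segment, the sum of the terms with $j<k$ is $L$-Lipschitz, and so is the $k$-th term if $k\ge1$. Choose $p\in[x,y]\setminus W_{k+1}$. For $j>k$,
$$|\hat g_j(x)|+|\hat g_j(y)|\le2^{-j}(\|x-p\|+\|p-y\|)=2^{-j}\|x-y\|.$$
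Adding these estimates proves the lemma. ∎

## 3. Proof of Theorem A

### 3.1. Rotated Haar systems

Let $\mathbb T=\mathbb R/\mathbb Z$. We realize $L_1$ as $L_1(\Omega)$, where $\Omega=\mathbb T^{\{0,1,2,\dots\}}$ carries Haar measure and has points $\sigma=(\sigma_0,\sigma_1,\dots)$.

Let $D$ be the tree of finite sequences $t=(t_0,\dots,t_{n-1})$ of signs, including the empty sequence. We write $|t|=n$ for the length, $t|j$ for the initial segment of length $j$, and $t\pm$ for the two successors. Let $G$ be the compact group $\mathbb T^D$. Let $c_{00}(D)$ be the space of finitely supported real families, with unit vectors $\mathbf 1_t$. We also view its elements, modulo $1$, as elements of $G$.

Let $b^+$ and $b^-$ be the indicators of $[0,\frac12)$ and $[\frac12,1)$ in $\mathbb T$. For $\theta\in G$ set
$$\chi_t^\theta(\sigma)=\prod_{j<|t|}b^{t_j}(\sigma_j+\theta_{t|j}),\qquad p_t^\theta=2^{|t|}\chi_t^\theta,\qquad \eta_t^\theta=2^{|t|}(\chi_{t+}^\theta-\chi_{t-}^\theta).$$
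Each $\chi_t^\theta$ is the indicator of a set of measure $2^{-|t|}$, and $\chi_t^\theta=\chi_{t+}^\theta+\chi_{t-}^\theta$. Thus $(\eta_t^\theta)$ is a copy of the $L_1$-normalized Haar system. The norm
$$\|a\|_H=\Big\|\sum_ta_t\eta_t^\theta\Big\|_1\qquad(a\in c_{00}(D))$$
does not depend on $\theta$, and $|a_t|\le\|a\|_H$.

The *branch vector* $\beta_t=\sum_{j<|t|}t_j\mathbf 1_{t|j}$ corresponds to the function $p_t^\theta-1$, so $\|\beta_t\|_H\le2$. Every linear map $A$ from $c_{00}(D)$ into a normed space satisfies
$$\|Aa\|\le\|a\|_H\,\sup_t\|A\beta_t\|.\tag{2}$$
Indeed, for large $n$ we can write $\sum a_s\eta_s^\theta=\sum_{|t|=n}c_tp_t^\theta$ with $\sum|c_t|=\|a\|_H$ and $\sum c_t=0$. Hence $a=\sum c_t\beta_t$.

### 3.2. A torus in $L_1$

Given positive numbers $(\rho_n)$, write $\rho_t=\rho_{|t|}$ and $\rho a=(\rho_ta_t)_t$.

**Proposition 2.** *There are positive rationals $\rho_n$, a continuous map $\Phi:G\to L_1$, open sets $L_1=U_0\supset U_1\supset\cdots\supset\Phi(G)$, and $C^1$ maps $\Theta_t:U_{|t|+1}\to\mathbb T$ such that, for every $\theta\in G$:*

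**(a)** *$\|\Phi(\theta+a)-\Phi(\theta)\|_1\le4\|\rho a\|_H$ for all $a\in c_{00}(D)$;*

**(b)** *$\Theta_t(\Phi(\theta))=\theta_t$ for all $t\in D$;*

**(c)** *$\big\|\big(\rho_t\,d\Theta_t(\Phi(\theta))w\big)_{|t|<n}\big\|_H\le10\|w\|_1$ for all $n$ and all $w\in L_1$.*

*Proof.* **Construction of $\Phi$.** Choose $C^\infty$ functions $u_n:\mathbb T\to[0,1]$, supported in $(0,\frac12)$, such that
$$\sum_{n\ge0}\big(1-2\|u_n\|_2^2\big)\le\tfrac12.\tag{3}$$
The numbers $q_n=\prod_{j\le n}(2\|u_j\|_2^2)$ decrease and lie in $[\frac12,1]$. Put $u_n^+=u_n$, $u_n^-=u_n(\cdot-\frac12)$ and $h_n=u_n^+-u_n^-$. Let $H_n$ be the primitive of $h_n$ on $\mathbb T$ with mean zero. Define
$$\psi_t^\theta(\sigma)=\prod_{j<|t|}u_j^{t_j}(\sigma_j+\theta_{t|j}),\qquad \Phi_n(\theta)(\sigma)=\sum_{|t|=n}\psi_t^\theta(\sigma)H_n(\sigma_n+\theta_t).$$
Write $\partial_s=\partial/\partial\theta_s$. Both $\psi_t^\theta$ and $\partial_s\psi_t^\theta$ vanish wherever $\chi_t^\theta$ does. In particular $|\Phi_n(\theta)|\le1$.

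The map $\Phi_n$ depends smoothly on finitely many coordinates, so
$$M_n=\sup_\theta\sum_{|s|<n}\|\partial_s\Phi_n(\theta)\|_1<\infty .$$
Choose decreasing positive rationals $\rho_n$ such that $r_n=2^n\rho_n$ satisfies $r_n\le2^{-n}$ and, for $n\ge1$, $r_nM_n\le2^{-n}\rho_{n-1}$. Then $\Phi=\sum_nr_n\Phi_n$ is continuous.

**Proof of (a).** Put $\tilde p_t=2^{|t|}\psi_t^\theta$ and $\tilde\eta_t=2^{|t|}(\psi_{t+}^\theta-\psi_{t-}^\theta)$. For $|t|=n$,
$$\pm\tilde\eta_t=\tilde p_{t\pm}-\tilde p_t+\tilde p_t\cdot(1-u_n^+-u_n^-)(\sigma_n+\theta_t).$$
Here $\|\tilde p_t\|_1\le1$, and the last term has norm at most $1-2\|u_n\|_1\le1-2\|u_n\|_2^2$. Summing along a branch and using (3) gives $\|\sum_{j<|t|}t_j\tilde\eta_{t|j}\|_1\le3$. By (2),
$$\Big\|\sum_t\rho_ta_t\tilde\eta_t\Big\|_1\le3\|\rho a\|_H .$$

For large $N$, the derivative of $\sum_{n\le N}r_n\Phi_n$ at $\theta$ in the direction $a$ is
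$$\sum_t\rho_ta_t\tilde\eta_t+\sum_{n=1}^Nr_n\sum_{|s|<n}a_s\,\partial_s\Phi_n(\theta).$$
Since $|a_s|\le\|\rho a\|_H/\rho_{n-1}$ for $|s|<n$, the second sum has norm at most $\|\rho a\|_H$. Integrating along the path from $\theta$ to $\theta+a$ and letting $N\to\infty$ gives (a).

**Recovering one angle.** For $v\in L_1(\mathbb T)$ let $\hat v(1)=\int v(s)e^{-2\pi is}ds$. We have $\hat H_n(1)\ne0$, because $\int h_n(s)\sin(2\pi s)\,ds>0$. On the open set $\{v:\hat v(1)\ne0\}$ define $C^1$ maps into $\mathbb T$ by
$$\gamma_n(v)=\frac1{2\pi}\arg\frac{\hat v(1)}{\hat H_n(1)},\qquad \alpha_n(v)=\gamma_n(v)+\|h_n\|_2^{-2}\int v(s)\,h_n(s+\gamma_n(v))\,ds .$$
Let $v=c+H_n(\cdot+\varphi)$ with $c$ constant. Then $\gamma_n(v)=\varphi$, and
$$\int v\,h_n(\cdot+\varphi)=0,\qquad \int v\,h_n'(\cdot+\varphi)=-\|h_n\|_2^2 .$$
So the two terms of $d\alpha_n(v)$ containing $d\gamma_n(v)$ cancel, and
$$\alpha_n(v)=\varphi,\qquad d\alpha_n(v)w=\|h_n\|_2^{-2}\int w(s)\,h_n(s+\varphi)\,ds.\tag{4}$$
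In particular, $d\alpha_n(v)$ annihilates constants.

**Construction of $\Theta_t$ and proof of (b).** Suppose that $\Theta=(\Theta_s)_{|s|<n}$ has been defined on $U_n$ and satisfies (b). Let $|t|=n$. The function $\psi_t^\theta$ depends only on $(\theta_s)_{|s|<n}$ and on $\sigma_0,\dots,\sigma_{n-1}$. The number
$$\kappa_n=r_n\|\psi_t^\theta\|_2^2=r_n\prod_{j<n}\|u_j\|_2^2$$
does not depend on $\theta$. Define $A_t(\theta):L_1(\Omega)\to L_1(\mathbb T)$ by
$$(A_t(\theta)y)(\sigma_n)=\kappa_n^{-1}\int y\,\psi_t^\theta\prod_{j\ne n}d\sigma_j .$$
This operator depends smoothly, in operator norm, on $(\theta_s)_{|s|<n}$. Hence $v_t(y)=A_t(\Theta(y))y$ is a $C^1$ map on $U_n$. We claim that
$$A_t(\theta)\Phi(\theta)=\text{const}+H_n(\cdot+\theta_t),\qquad (\partial_sA_t)(\theta)\Phi(\theta)=\text{const}\quad(|s|<n).\tag{5}$$

In both expressions, the terms $\Phi_k$ with $k<n$ contribute constants, since they do not depend on $\sigma_n$. The terms with $k>n$ contribute zero, as one sees by integrating first in $\sigma_k$. By disjointness of supports, only the summand of $\Phi_n$ indexed by $t$ can contribute. In the first expression it gives $H_n(\cdot+\theta_t)$. In the second it gives zero, because $\int\psi_t^\theta\,\partial_s\psi_t^\theta=\frac12\partial_s\|\psi_t^\theta\|_2^2=0$. This proves (5).

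Let $U_{n+1}$ be the set of $y\in U_n$ such that $\widehat{v_t(y)}(1)\ne0$ for all $|t|=n$, and put $\Theta_t=\alpha_n\circ v_t$ there. By (4) and (5), the open set $U_{n+1}$ contains $\Phi(G)$, and (b) holds.

**Proof of (c).** Apply the chain rule at $\Phi(\theta)$. By (4) and (5), the terms involving $\partial_sA_t$ vanish. Since $\kappa_n\|h_n\|_2^2=\rho_nq_n$, we obtain
$$\rho_t\,d\Theta_t(\Phi(\theta))w=q_{|t|}^{-1}\int_\Omega w\,(\psi_{t+}^\theta-\psi_{t-}^\theta).$$
It therefore suffices to show that, for each $\sigma$, the vector
$$\zeta(\sigma)=\big(q_{|s|}^{-1}(\psi_{s+}^\theta-\psi_{s-}^\theta)(\sigma)\big)_{|s|<n}$$
has norm at most $10$. Let $t$ be the node of length $n$ with $\chi_t^\theta(\sigma)=1$. Then
$$\zeta(\sigma)=\sum_{j<n}c_j\,(\beta_{t|(j+1)}-\beta_{t|j}),\qquad c_j=q_j^{-1}\psi_{t|(j+1)}^\theta(\sigma).$$
The sequence $(c_j)$ is the product of a nondecreasing sequence in $[1,2]$ and a nonincreasing sequence in $[0,1]$. So it is bounded by $2$ and has total variation at most $3$. Summation by parts gives $\|\zeta(\sigma)\|_H\le2(2+3)=10$. ∎

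### 3.3. A quotient map

Let $X$ be an infinite-dimensional Banach space with a basis $(e_k)_{k\ge1}$. After renorming, we may assume that the basis is normalized and monotone. Let $e_k^*$ be the coordinate functionals, so that $\|e_k^*\|\le2$. Let $P_k$ be the basis projections and let $X_{00}=\operatorname{span}\{e_k\}$.

Put $\varepsilon_k=2^{-k-1}$, $N_0=0$ and $N_k=N_{k-1}+2/\varepsilon_k$. We define a stopped random walk in $X$. Let $x_\emptyset=0$, and for $N_{k-1}\le|t|<N_k$ let
$$\xi_t=\begin{cases}\varepsilon_ke_k&\text{if }\|x_t\|\le2,\\0&\text{otherwise,}\end{cases}\qquad\qquad x_{t\pm}=x_t\pm\xi_t .$$
Define $T:c_{00}(D)\to X_{00}$ by $Ta=\sum_ta_t\xi_t$.

**Lemma 3.** *We have $\|Ta\|\le3\|a\|_H$. Every $x\in X_{00}$ equals $Ta$ for some $a\in c_{00}(D)$ with $\|a\|_H\le4\|x\|$.*

*Proof.* Since $T\beta_t=x_t$ and $\|x_t\|\le3$, the first assertion follows from (2).

Let $x\in P_nX$ with $\|x\|\le1$. Round its $k$-th coordinate to a nearest even multiple of $\varepsilon_k$. This gives $x'\in P_nX$ with $\|x-x'\|\le\frac12$ and all coordinates in $[-2,2]$.

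For $k=1,\dots,n$, use the $k$-th block of $2/\varepsilon_k$ steps as follows. First walk straight from $P_{k-1}x'$ to $P_kx'$. An even number of steps remains; use them alternately with signs $+$ and $-$. By monotonicity and convexity, every point visited has norm at most $\frac32+\varepsilon_k\le2$, so the walk is not stopped. Hence $x'=T\beta_t$ for some $t$ of length $N_n$.

Repeat the argument with $2(x-x')\in P_nX$, and so on. All the branch vectors used lie in one finite-dimensional subspace of $c_{00}(D)$. Summing the geometric series gives $x=Ta$ with $\|a\|_H\le4$. ∎

For fixed $k$, the numbers $\rho_te_k^*(\xi_t)$ are rational, and only finitely many are nonzero. Choose $s_k>0$ such that they all belong to $s_k\mathbb Z$. Then
$$\pi_k:G\to\mathbb R/s_k\mathbb Z,\qquad\pi_k(\theta)=\sum_t\rho_te_k^*(\xi_t)\,\theta_t$$
is a well-defined continuous homomorphism, and
$$\pi_k(a)=e_k^*(T(\rho a))\bmod s_k\qquad(a\in c_{00}(D)).\tag{6}$$

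### 3.4. Factoring the identity of $X$ through $\mathcal F(L_1)$

**Step 1: a Lipschitz map $R:X\to\mathcal F(L_1)$.** Let $\nu$ be the Haar probability measure on the compact group $\Lambda=\bigcap_k\ker\pi_k$. For $x\in X_{00}$, choose $a$ with $T(\rho a)=x$ and define the Bochner integral
$$R(x)=\int_\Lambda\delta\big(\Phi(a+\theta)\big)\,d\nu(\theta).$$
By (6), two choices of $a$ differ modulo $1$ by an element of $\Lambda$. So $R$ is well defined.

Given also $x'\in X_{00}$, Lemma 3 provides $b$ with $T(\rho b)=x'-x$ and $\|\rho b\|_H\le4\|x'-x\|$. Computing $R(x')$ with $a+b$ and using Proposition 2(a), we get
$$\|R(x')-R(x)\|\le16\|x'-x\|.$$
Extend $R$ to $X$ by continuity. Its values lie in $\mathcal F(K)$, where $K=\Phi(G)\cup\{0\}$.

**Step 2: a Lipschitz map $f:L_1\to X$.** On $U_{N_k}$ consider the $C^1$ map
$$y\mapsto\sum_t\rho_te_k^*(\xi_t)\,\Theta_t(y)\in\mathbb R/s_k\mathbb Z .$$
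On the open set where its value is not $s_k/2$, let $g_k(y)$ be the representative in $(-s_k/2,s_k/2)$. By Proposition 2(b), $g_k(\Phi(\theta))$ represents $\pi_k(\theta)$ whenever $\pi_k(\theta)\neq s_k/2$.

Put $F_k=\sum_{j\le k}g_je_j$ wherever this is defined. Then
$$dF_k(y)w=T\big((\rho_t\,d\Theta_t(y)w)_{|t|<N_k}\big).$$
So $\|dF_k(y)\|\le30$ at every point $y\in\Phi(G)$ in the domain of $F_k$.

We now choose open sets $V_k\subset W_k\subset V_{k-1}$ and numbers $0<\lambda_k<\min\{2^{-k},s_k/2\}$ such that $\Phi(G_k)\subset V_k$, where
$$G_k=\{\theta\in G:\ \pi_j(\theta)\in[0,\lambda_j]\bmod s_j\ \text{ for all }j\le k\}.$$
Start with $V_0=L_1$ and $G_0=G$. At stage $k$, put
$$W_k=\{y\in V_{k-1}:\ g_k\text{ is defined at }y,\ \|dF_k(y)\|<31\},$$
$$V_k=\{y\in W_k:\ |g_k(y)|<\tau_k(y)\},$$
with $\tau_k$ as in (1). Both sets are open. If $\theta\in G_{k-1}$ and $\pi_k(\theta)=0$, then $\Phi(\theta)\in V_k$. Thus the compact set $\pi_k\big(G_{k-1}\setminus\Phi^{-1}(V_k)\big)$ does not contain $0$, and every sufficiently small $\lambda_k$ works.

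Lemma 1 applies with $v_k=e_k$ and $L=62$. It yields a Lipschitz map $f=\sum_k\hat g_ke_k:L_1\to X$. Consider the compact cube
$$Q=\Big\{\sum_kx_ke_k:\ 0\le x_k\le\lambda_k\Big\}\subset X .$$
If $x\in Q$ and $\pi_k(\theta)=x_k\bmod s_k$ for all $k$, then $\Phi(\theta)\in V_k$ for all $k$, and so $f(\Phi(\theta))=x$.

Let $B:\mathcal F(L_1)\to X$ be the bounded linear operator with $B\delta(y)=f(y)-f(0)$. By (6) and the preceding observation,
$$BR(x)=x-f(0)\tag{7}$$
for $x\in Q\cap X_{00}$. By continuity, (7) holds for all $x\in Q$.

**Step 3: linearization.** Following [GK, GO], give $Q$ the product of the uniform probability measures on the intervals $[0,\lambda_k]$. Define a linear map $S:X_{00}\to\mathcal F(K)$ by
$$Se_k=\frac1{\lambda_k}\int_Q\big[R(x+(\lambda_k-x_k)e_k)-R(x-x_ke_k)\big]\,dx .$$
By (7), $BSe_k=e_k$.

Let $v\in P_nX$ and $\phi\in B_{\mathrm{Lip}_0(L_1)}$. The function $x\mapsto\langle R(x),\phi\rangle$ is $16$-Lipschitz. Apply Rademacher's theorem and the fundamental theorem of calculus in the first $n$ variables, with the other variables fixed. This shows that $\langle Sv,\phi\rangle$ is the average over $Q$ of the derivative of this function in the direction $v$. Hence $\|Sv\|\le16\|v\|$.

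Thus $S$ extends to a bounded operator $X\to\mathcal F(K)\subset\mathcal F(L_1)$ with $BS=\mathrm{Id}_X$.

### 3.5. Conclusion

Taking $X=\mathbf P$ gives a copy of $\mathbf P$ in $\mathcal F(K)$ that is complemented in $\mathcal F(L_1)$, and hence also in $\mathcal F(K)$.

The space $\mathcal F(L_1)$ is separable, and it has the BAP because $L_1$ does [GK, Theorem 5.3]. Let $E$ be either $\mathcal F(L_1)$ or $\mathbf P$, and let $Z=\ell_1(\mathbf P)$. Each of $E$ and $Z$ is isomorphic to a complemented subspace of the other, and $Z\cong\ell_1(Z)$. Pełczyński's decomposition method gives $E\cong E\oplus Z\cong Z$. Therefore $\mathcal F(L_1)\cong\mathbf P$. ∎

## 4. Proof of Theorem B

In Sections 4 and 5, $X=Y^*$ is a separable dual space. On the unit ball of $\mathrm{Lip}_0(X)$, the weak$^*$ topology is compact and metrizable, and it is the topology of pointwise convergence.

We will use the following observation. If $(u_n)$ are $L$-Lipschitz functions and at most $c$ of them are nonzero at any point, then all their finite signed sums are $2cL$-Lipschitz.

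### 4.1. Tight functionals and control measures

Call $z\in\mathrm{Lip}_0(X)^*$ *tight* if for every $\varepsilon>0$ there is a compact set $K\subset X$ such that $|z(f)|\le\varepsilon\operatorname{Lip}f$ whenever $f|_K=0$.

We use the following theorem of Aliaga, Pernecká and Quero [APQ, Theorem 2.7], which builds on [ANPP]:

> If $\Gamma$ is a $(V^*)$-set in the free space over a complete metric space $M$, then for every $\varepsilon>0$ there is a compact set $K\subset M$ with $\Gamma\subset\mathcal F(K)+\varepsilon B_{\mathcal F(M)}$.

**Lemma 4.** *A functional $z\in\mathrm{Lip}_0(X)^*$ is $\sigma$-additive and tight in each of the following cases:*

**(a)** *$z$ lies in the weak$^*$ closure of a $(V^*)$-set $\Gamma\subset\mathcal F(X)$;*

**(b)** *$z(f)=z_0(f|_M)$, where $0\in M\subset X$ is proper and $z_0\in\mathcal F(M)^{**}$ is $\sigma$-additive.*

*Proof.* (a) Tightness follows from the theorem just quoted. Let $\sum u_n$ be WUC. Then
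$$\sup_{\mu\in\Gamma}\Big|\Big\langle\mu,\sum_{n>N}u_n\Big\rangle\Big|\to0\qquad(N\to\infty).$$
Otherwise, the sums over suitable disjoint finite blocks would form a WUC series contradicting the definition of a $(V^*)$-set. Hence $z(\sum_{n>N}u_n)\to0$, which is $\sigma$-additivity.

(b) Restriction to $M$ preserves WUC series and their pointwise sums, so $z$ is $\sigma$-additive. Put
$$\phi_j(x)=\max\{0,\min\{1,2-2^{-j}\|x\|\}\}.$$
For $f\in\mathrm{Lip}_0(X)$ we have $\operatorname{Lip}(f\phi_j)\le3\operatorname{Lip}f$. The series $\sum_jf(\phi_{j+1}-\phi_j)$ is WUC, since at most two of its terms are nonzero at any point. Therefore $z(f\phi_j)\to z(f)$.

This convergence is uniform over $\operatorname{Lip}f\le1$. If it were not, there would be $\varepsilon>0$, indices $j_1<k_1<j_2<k_2<\cdots$ and $1$-Lipschitz functions $f_n$ with $z\big(f_n(\phi_{k_n}-\phi_{j_n})\big)>\varepsilon$. These products are $6$-Lipschitz, and at most one is nonzero at any point. Their partial sums are then bounded, which contradicts the boundedness of $z$.

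Finally, if $f$ vanishes on the compact set $M\cap2^{j+1}B_X$, then $z(f\phi_j)=0$. So $z$ is tight. ∎

**Lemma 5.** *If $z$ is tight and $\varepsilon>0$, there is a finite positive Borel measure $m$ on $X$ such that*
$$|z(f)|\le\int\operatorname{lip}f\,dm+\varepsilon\operatorname{Lip}f\qquad(f\in\mathrm{Lip}_0(X)).\tag{8}$$

*Proof.* Take $K$ from the definition of tightness for $\varepsilon/2$. Enlarging it, we may assume that $K$ is compact, convex and contains $0$.

By convexity, $f|_K$ is $\lambda$-Lipschitz, where $\lambda=\max_K\operatorname{lip}f$. Let $\tilde f$ be a $\lambda$-Lipschitz extension of $f|_K$ to $X$. Then
$$z(f)=z(\tilde f)+z(f-\tilde f)\le\|z\|\max_K\operatorname{lip}f+\varepsilon\operatorname{Lip}f .$$
For probability measures $p$ on $K$, consider
$$\Psi(p,f)=\|z\|\int\operatorname{lip}f\,dp+\varepsilon\operatorname{Lip}f-z(f).$$
This function is convex in $f$, and it is affine and weak$^*$ upper semicontinuous in $p$. We have shown that $\max_p\Psi(p,f)\ge0$ for each $f$. By Ky Fan's minimax theorem, a single $p$ satisfies $\Psi(p,f)\ge0$ for all $f$. Take $m=\|z\|p$ and apply this to $\pm f$. ∎

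### 4.2. Smooth functions and convex blocks

Let $\mathcal C$ be the space of $C^1$ functions $f\in\mathrm{Lip}_0(X)$ such that $df(x)\in Y$ for every $x$.

**Lemma 6.** *The unit ball $B_{\mathcal C}$ is weak$^*$ dense in $B_{\mathrm{Lip}_0(X)}$.*

*Proof.* Fix $f\in B_{\mathrm{Lip}_0(X)}$, points $x_1=0,x_2,\dots,x_n$, and $\varepsilon>0$. Choose $y_{ij}\in B_Y$ with $\langle y_{ij},x_j-x_i\rangle\ge\|x_j-x_i\|-\varepsilon$. The function
$$g(x)=\min_i\max_j\big(f(x_i)+\langle y_{ij},x-x_i\rangle\big)$$
satisfies $f(x_k)-\varepsilon\le g(x_k)\le f(x_k)$ for every $k$. The function $\min_i\max_j$ on $\mathbb R^{n^2}$ is $1$-Lipschitz for the supremum norm. Replace it by a close mollification, and subtract from the resulting function on $X$ its value at $0$. This gives the required approximation in $B_{\mathcal C}$. ∎

A *convex block sequence* of $(F_n)$ is a sequence of convex combinations taken over successive finite sets of indices.

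**Lemma 7.** *Let $m$ be a finite positive Borel measure on $X$, and let $F_n:X\to Y$ be uniformly bounded Borel maps.*

**(a)** *Some convex block sequence $(F_n')$ is weakly Cauchy at $m$-almost every point.*

**(b)** *If $F_n(x)\to0$ weakly almost everywhere, some convex block sequence satisfies $\sum_n\int\|F_n'\|\,dm<\infty$.*

**(c)** *If $Y$ has $(u)$, there is a convex block sequence such that $\sum_n(F_{n+1}'(x)-F_n'(x))$ is WUC for almost every $x$.*

*Proof.* Let $(x_j)$ be dense in $B_X$.

(a) The maps $x\mapsto(2^{-j}\langle F_n(x),x_j\rangle)_j$ are bounded in the Hilbert space $L_2(m;\ell_2)$. By weak compactness and Mazur's lemma, some convex block sequence converges in norm. A subsequence of it converges almost everywhere. This suffices, because $(x_j)$ is dense in $B_{Y^*}$.

(b) Since $Y^*$ is separable, $L_1(m;Y)^*=L_\infty(m;Y^*)$. By dominated convergence, $F_n\to0$ weakly in $L_1(m;Y)$. Now apply Mazur's lemma.

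(c) By (a), we may assume that $(F_n(x))$ is weakly Cauchy almost everywhere. Consider the set of pairs $(x,(s_n))\in X\times Y^{\mathbb N}$ such that
$$\sup_{N,\pm}\Big\|\sum_{n\le N}\pm(s_{n+1}-s_n)\Big\|<\infty\quad\text{and}\quad\lim_n\langle F_n(x)-s_n,x_j\rangle=0\ \text{ for all }j.$$
This set is Borel, and by $(u)$ almost all of its $x$-sections are nonempty. The Jankov–von Neumann theorem [K, 18.1] gives an $m$-measurable selection $x\mapsto(s_n(x))$. After changing it on a null set, we may take it to be Borel and pointwise bounded.

Apply (b) to $(F_n-s_n)/(1+\sup_k\|F_k-s_k\|)$. We get convex blocks $F_n'$ and $s_n'$, with the same coefficients, such that $\sum_n\|F_n'(x)-s_n'(x)\|<\infty$ almost everywhere.

A convex block sequence is an average of subsequences. So passing to convex blocks does not increase the total variation of a scalar sequence. Hence $\sum(s_{n+1}'(x)-s_n'(x))$ is WUC almost everywhere, and (c) follows. ∎

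### 4.3. The main step

**Proposition 8.** *If $Y$ has $(u)$, then every tight $\sigma$-additive $z\in\mathrm{Lip}_0(X)^*$ belongs to $\mathcal F(X)$.*

*Proof.* We first prove:
$$\text{if }f_n\in B_{\mathcal C}\text{ and }f_n\to f\text{ pointwise, then }z(f_n)\to z(f).\tag{9}$$
Suppose not. After passing to a subsequence and possibly replacing $z$ by $-z$, we have $z(f-f_n)\ge c>0$ for all $n$. Fix $0<\varepsilon<c/12$ and a measure $m$ satisfying (8).

Our assumptions on $(f_n)$ pass to convex blocks. By Lemma 7(c), we may therefore assume that the lower semicontinuous function
$$\operatorname{var}(x)=\sup_{v\in B_X}\sum_n|\langle df_{n+1}(x)-df_n(x),v\rangle|$$
is finite almost everywhere. Choose $L\ge2$ with $m\{\operatorname{var}\ge L\}<\varepsilon$.

We construct open sets $W_k$ and indices $n_1<n_2<\cdots$, starting from $W_1=X$. Given $W_k$, the function $\tau_k$ of (1) is positive on $W_k$. By pointwise convergence, we can choose $n_k$ so that $g_k=f-f_{n_k}$ satisfies
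$$m\{x\in W_k:|g_k(x)|\ge\tau_k(x)\}<2^{-k}\varepsilon .$$
The function
$$\operatorname{var}_k(x)=\max_\pm\Big\|\sum_{j<k}\pm\big(df_{n_{j+1}}(x)-df_{n_j}(x)\big)\Big\|$$
is continuous and is at most $\operatorname{var}(x)$. Put
$$W_{k+1}=\{x\in W_k:\ |g_k(x)|<\tau_k(x),\ \operatorname{var}_k(x)<L\}.$$
Then $m(X\setminus W_k)<2\varepsilon$ for every $k$.

The functions $\hat g_k=[g_k]_{\tau_k}$ are $2$-Lipschitz, vanish at $0$, and tend to zero uniformly. Since $\hat g_k=g_k$ on the open set $W_{k+1}$, inequality (8) gives
$$|z(g_k-\hat g_k)|\le4\cdot2\varepsilon+4\varepsilon=12\varepsilon .$$
Hence
$$z(\hat g_k)\ge c-12\varepsilon>0\quad\text{for all }k.\tag{10}$$

Next we show that $\sum_k(\hat g_k-\hat g_{k+1})$ is WUC. Let $(\omega_k)_{k\ge1}$ be a finitely supported sequence in $\{0,\pm1\}$. Put $\omega_0=0$ and $v_k=(\omega_k-\omega_{k-1})/2$. Then
$$\sum_{j\le k}v_jg_j=\frac12\Big(\sum_{j<k}\omega_j(f_{n_{j+1}}-f_{n_j})+\omega_kg_k\Big).$$
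On $W_{k+1}$, this function has local Lipschitz constant at most $(L+2)/2\le L$. By Lemma 1,
$$\operatorname{Lip}\Big(\sum_k\omega_k(\hat g_k-\hat g_{k+1})\Big)=2\operatorname{Lip}\Big(\sum_kv_k\hat g_k\Big)\le2(2L+1).$$
So the series is WUC, and its pointwise sum is $\hat g_1$. By $\sigma$-additivity, $z(\hat g_k)\to0$. This contradicts (10) and proves (9).

Now let $h_j\to h$ weak$^*$ in $B_{\mathrm{Lip}_0(X)}$. By Lemma 6 and (9), there are $f_j\in B_{\mathcal C}$ such that $|z(f_j)-z(h_j)|<1/j$ and $f_j$ is within $1/j$ of $h_j$ in a fixed metric for the weak$^*$ topology. Then $f_j\to h$, so (9) gives $z(h_j)\to z(h)$. Thus $z$ is weak$^*$ continuous on the unit ball, and $z\in\mathcal F(X)$ by the Banach–Dieudonné theorem. ∎

*Proof of Theorem B.* By Lemma 4(a) and Proposition 8, the weak$^*$ closure in the bidual of any $(V^*)$-set in $\mathcal F(X)$ is contained in $\mathcal F(X)$. Such a set is therefore relatively weakly compact.

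Let $M\subset X$ be proper. After a translation, we may assume that its base point is $0$. Let $z_0\in\mathcal F(M)^{**}$ be $\sigma$-additive. By Lemma 4(b) and Proposition 8, the functional $z(f)=z_0(f|_M)$ belongs to $\mathcal F(X)$. It annihilates all functions vanishing on $M$, so $z\in\mathcal F(M)$. Every Lipschitz function on $M$ extends to $X$, and hence $z_0=z$. ∎

## 5. Proof of Theorem C

Suppose that $(\mu_n)\subset\mathcal F(X)$ is equivalent to the unit vector basis of $c_0$. After scaling, its biorthogonal functionals extend to elements of $\mathrm{Lip}_0(X)$ of norm at most $\frac12$. By Lemma 6, there are $f_n\in\frac12B_{\mathcal C}$ with
$$|\langle\mu_n,f_n\rangle-1|+\sum_{j<n}|\langle\mu_j,f_n\rangle|<\frac1n .$$
For each $n$ we have $\sum_j|\langle\mu_j,f_n\rangle|<\infty$. Passing to a subsequence of the pairs $(\mu_n,f_n)$, we may therefore assume that $\sum_{j\ne n}|\langle\mu_j,f_n\rangle|\to0$ and that $(f_n)$ converges pointwise.

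For $I\subset\mathbb N$, let $z_I=w^*\text{-}\sum_{n\in I}\mu_n\in\mathcal F(X)^{**}$. Then
$$z_I(f_n)-\mathbf 1_I(n)\to0.\tag{11}$$
Every operator from $c_0$ to $\ell_1$ is compact. So the sums of the $\mu_n$ over finite sets of indices form a $(V^*)$-set. By Lemma 4(a), each $z_I$ is tight.

Fix disjoint infinite sets $J_1,J_2,\ldots\subset\mathbb N$. We construct inductively sets $I_i\subset J_i$, sequences $(u_k^i)_k$ in $B_{\mathcal C}$, and measures $m_i$.

At stage $i$, let $m=m_1+\dots+m_{i-1}$ (with $m=0$ if $i=1$). By Lemma 7(a), there is a convex block sequence $(f_k')$ of $(f_n)_{n\in J_i}$ whose derivatives are weakly Cauchy $m$-almost everywhere. Let $I_i$ be the set of indices used in the even blocks, and put $z_i=z_{I_i}$. By Lemma 7(b) and (11), some convex block sequence $(u_k^i)_k$ of $(f_{2k}'-f_{2k+1}')_k$ satisfies
$$u_k^i\to0\text{ pointwise},\qquad z_i(u_k^i)\to1,\qquad\sum_k\int\|du_k^i\|\,dm<\infty .$$
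Let $m_i$ satisfy (8) for $z_i$ with $\varepsilon=\frac1{10}$. Choose $a_i\in(0,1)$ with $a_im_i(X)<\frac1{10}$. By Chebyshev's inequality, after discarding finitely many $k$ the open set
$$O_i=\bigcup_k\{x:\|du_k^i(x)\|>a_i\}$$
satisfies $m(O_i)<2^{-i}/10$. This completes the induction.

We have $m_i(\bigcup_{j>i}O_j)<\frac1{20}$. By inner regularity there are compact sets
$$C_i\subset O_i\setminus\bigcup_{j>i}O_j\quad\text{with}\quad m_i(O_i\setminus C_i)<\tfrac1{10}.$$
These sets are pairwise disjoint.

Fix $N$. Choose disjointly supported functions $\tau^1,\dots,\tau^N\ge0$ such that $\tau^i$ is $a_i$-Lipschitz and positive on $C_i$. The functions $u_k^i$ tend to zero uniformly on $C_i$. So for large $k$, the function $u^i=u_k^i$ satisfies $|u^i|<\tau^i$ on $C_i$ and $z_i(u^i)>\frac9{10}$.

Put $v_i=[u^i]_{\tau^i}$. The function $\operatorname{lip}(u^i-v_i)$ is zero on $C_i$, at most $2a_i$ outside $O_i$, and at most $2$ everywhere. By (8),
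$$|z_i(u^i-v_i)|\le2a_im_i(X)+2m_i(O_i\setminus C_i)+\tfrac2{10}<\tfrac6{10}.$$
Hence $z_i(v_i)>\frac3{10}$.

The $v_i$ are $1$-Lipschitz and disjointly supported, so $\operatorname{Lip}(\sum\pm v_i)\le2$. The sets $I_i$ are disjoint, so $\|\sum_{i\le N}\pm z_i\|\le C$ with $C$ independent of $N$. Averaging over independent random signs $\omega_i$ gives
$$\frac{3N}{10}<\sum_{i\le N}z_i(v_i)=\mathbb E\Big[\Big(\sum_{i\le N}\omega_iz_i\Big)\Big(\sum_{i\le N}\omega_iv_i\Big)\Big]\le2C .$$
This is impossible for large $N$. ∎

## 6. Proof of Corollary D

1. The space $\mathbf P$ contains $C[0,1]$, so $\mathcal F(L_1)$ is universal by Theorem A. A bi-Lipschitz embedding of $c_0$ into $L_1$ would give a linear embedding of $c_0$ into $L_1^{**}$ [HM]. This is impossible because $L_1^{**}$ has cotype $2$.

2. Apply Theorem B with $Y=c_0$.

3. For separable $X$, apply Theorem B with $Y=X^*$. In general, let $\Gamma\subset\mathcal F(X)$ be a $(V^*)$-set. Every separable subspace of $X$ lies in a complemented separable subspace [L]. So each sequence in $\Gamma$ lies in $\mathcal F(X_0)$ for some complemented separable $X_0\subset X$. Since $\mathcal F(X_0)$ is complemented in $\mathcal F(X)$, the sequence is a $(V^*)$-set in $\mathcal F(X_0)$. It therefore has a weakly convergent subsequence, and the Eberlein–Šmulian theorem applies.

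4. Apply Theorem B with $M=X=\mathbb R^n$.

5. The first case follows from [A, GK], as recalled in the introduction. In the second case, the basis is boundedly complete by James's theorem [LT, 1.c.10]. So $X$ is isomorphic to the dual of a space with an unconditional basis, and Theorem B applies.

6. The James space $J$ is isomorphic to a separable dual, so $\mathcal F(J)$ contains no $c_0$ by Theorem C. However, $J$ embeds linearly into $\mathcal F(J)$ [GK], and $J$ is not weakly sequentially complete. ∎
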